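\documentclass[11pt]{amsproc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\def\K{\mathbb K}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}
\def\A{\mathcal A}\def\B{\mathcal B}\def\M{\mathcal M}\def\N{\mathcal N}
\def\J{\mathcal J}\def\oc{\mathcal{OC}}\def\co{\mathcal{CO}}
\def\HH{\mathrm{HH}}\def\bH{\mathbf H}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title{Symplectic Cohomology and the Wrapped Fukaya Category without Non-degeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The image $I$ of the open-closed map is an ideal in the symplectic cohomology of a Liouville manifold. Ganatra proved that the open-closed and closed-open maps are isomorphisms if $1\in I$. We prove a version with no such hypothesis: $I^2$ always annihilates the kernels and cokernels of both maps, so they become isomorphisms once an element of $I$ is inverted. We then show that this localization cannot be avoided. In characteristic two, a closed, unobstructed, non-exact Lagrangian which is periodic under the Liouville flow forces $1\notin I$. Such Lagrangians exist in the torus bundle manifolds of dimension four, and for suitable Liouville structures on $\R^{2n}$, $n\geq4$. These structures on Euclidean space are therefore not symplectomorphic to any Weinstein manifold.
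\end{abstract}

\maketitle

\section{Introduction}

Kontsevich's conjecture relating quantum cohomology to the Hochschild cohomology of the Fukaya category has a counterpart for Liouville manifolds, going back to Seidel \cite{S}. Let $M^{2n}$ be a Liouville manifold, and let $\A$ be the wrapped Fukaya category of a collection of exact Lagrangians in $M$. The {\bf open-closed} and {\bf closed-open maps}
\begin{equation}\label{maps}
\HH_{*-n}(\A)\xrightarrow{\ \oc\ }SH^*(M)\xrightarrow{\ \co\ }\HH^*(\A)
\end{equation}
are maps of $SH^*(M)$-modules. One asks whether they are isomorphisms when $\A$ is large enough.

\begin{defn}
The {\bf open-closed ideal} $I(\A)\subset SH^*(M)$ is the image of $\oc$. The manifold $M$ is {\bf non-degenerate} if $1\in I(\A)$ for some $\A$, and {\bf degenerate} otherwise.
\end{defn}

The condition $1\in I(\A)$ is Abouzaid's generation criterion \cite{A}. Ganatra \cite[Theorem 1.1]{G} proved that it makes both maps in \eqref{maps} isomorphisms. His hypothesis has since been verified for Weinstein manifolds \cite{CDGG,GPS,Gao}, and his conclusion has been made $S^1$-equivariant \cite{G3}. For the non-Weinstein manifolds associated to Anosov flows, Cieliebak, Lazarev, Massoni and Moreno \cite{CLMM} showed that the cylinders over closed orbits fail the criterion, and left open whether other Lagrangians satisfy it.

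We address two remaining questions: what holds without the hypothesis, and whether it can actually fail. For the first, we have:

\begin{thm}\label{main}
Let $M$ be any Liouville manifold and $\A$ any collection as above, and put $I=I(\A)$.
\begin{enumerate}
\item[(a)] The cokernel of $\oc$ and the kernel and cokernel of $\co$ are annihilated by $I$. The kernel of $\oc$ is annihilated by $I^2$.
\item[(b)] For every bimodule $\B$, the geometric duality map $\HH_{*-n}(\A,\B)\to\HH^*(\A,\B)$ of \cite{G} has cokernel annihilated by $I$ and kernel annihilated by $I^2$.
\item[(c)] Let $S\subset SH^*(M)$ be a multiplicative set of homogeneous elements. Then
\[
S^{-1}\HH_{*-n}(\A)\longrightarrow S^{-1}SH^*(M)\longrightarrow S^{-1}\HH^*(\A)
\]
are both isomorphisms if and only if $S$ meets $I$.
\end{enumerate}
\end{thm}

Ganatra's theorem is the case $S=\{1\}$. We deduce Theorem \ref{main} algebraically from his Cardy condition, without the quilts and homotopy units of \cite{G}.

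Most of the paper concerns the second question. Write $\theta$ for the Liouville form and $\psi^t$ for its flow at time $\log t$. In Definition \ref{periodic} we introduce {\bf periodic} closed Lagrangians. The basic case is an embedded $K$ such that $d\theta$ vanishes on $\pi_2(M,K)$ and $K$ is Hamiltonian isotopic to $\psi^\lambda K$ for some $\lambda>1$.

\begin{thm}\label{obstruction}
Suppose the ground field has characteristic two. If $M$ contains a non-exact periodic Lagrangian, then $M$ is degenerate. Thus $\oc$ fails to be surjective for every collection $\A$.
\end{thm}

\begin{thm}\label{examples}
The following contain non-exact periodic Lagrangians, and so are degenerate in characteristic two:
\begin{enumerate}
\item[(a)] the four-dimensional torus bundle manifolds of Geiges and Mitsumatsu \cite{Ge,Mit};
\item[(b)] the completion of a simply connected six-dimensional Liouville domain with $c_1=0$, which has a smooth handle decomposition with handles of index at most $3$;
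\item[(c)] for each $n\geq4$, the completion of a Liouville structure on the closed ball $B^{2n}$.
\end{enumerate}
\end{thm}

\begin{cor}\label{notweinstein}
None of these manifolds is symplectomorphic to a Weinstein manifold, of finite or infinite type. In particular, for every $n\geq4$ there is a finite type Liouville structure on $\R^{2n}$ which is not symplectomorphic to a Weinstein manifold.
\end{cor}

To our knowledge these are the first degenerate Liouville manifolds. The earlier non-Weinstein Liouville manifolds known to us, beginning with McDuff's \cite{Mc}, have topology above the middle dimension. The corollary shows that this is not the only obstruction, in every dimension $2n\geq6$. For that problem see \cite{CE,EOY}. By contrast, Eliashberg, Ogawa and Yoshiyasu \cite{EOY} showed that it is the only obstruction for products with $\C$.

Here is the idea behind Theorem \ref{obstruction}. The category $\A$ is defined over the ground field, whereas $K$ gives a module $\M$ over the Novikov field. The flow $\psi^t$ acts on $\M$ by the substitution $q\mapsto q^t$. If $K$ is periodic, then $\M$ is invariant under infinitely many substitutions. An algebraic argument then shows that differentiating structure constants in the Novikov variables acts trivially on a certain bar complex. Geometrically, this derivative twists $K$ by a non-trivial local system, and the Cardy condition shows that the twist is detected whenever $\oc$ hits the unit.

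Several ingredients have precedents. Kartal \cite{K} used algebraicity to show that Floer ranks along a symplectic flow are constant at all but finitely many times. Our specialization argument is in the same spirit, for the Liouville flow. The derivative is a Kodaira--Spencer class, as in Perutz--Sheridan \cite{PS}. Our moduli spaces adapt those of Abouzaid \cite{A,A2}. The generation criterion was extended to monotone Lagrangians, and to eigensummands of symplectic cohomology, by Ritter--Smith \cite{RS}.

\begin{rem}
Characteristic two lets us dispense with orientations and gradings on $K$. Reduction modulo two gives degeneracy over $\Z$ as well. We do not treat other characteristics in Theorem \ref{obstruction}, and we do not decide whether $\co$ can be an isomorphism in our examples.
\end{rem}

\subsection{Contents of paper}
Section \ref{algebra} contains two algebraic results, and the first yields Theorem \ref{main} in Section \ref{ideal}. Section \ref{floer} sets up Floer theory with one non-exact boundary condition. Theorem \ref{obstruction} is proved in Section \ref{cardy}, and Theorem \ref{examples} and Corollary \ref{notweinstein} in Section \ref{consequences}. Appendix \ref{compactness} supplies the compactness estimate.

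\subsection*{Conventions}
We use the setting of \cite[\S3--5]{G} over a field $\K$. Thus Liouville manifolds have finite type and $2c_1=0$, objects of $\A$ are exact, cylindrical, graded and spin, and Hamiltonians equal $r^2$ at infinity. Sections \ref{dualitymaps} and \ref{ideal} hold in any characteristic, and there $\pm$ denotes a sign depending only on degrees. Elsewhere $\operatorname{char}\K=2$ and gradings are ignored.

\section{Algebraic preliminaries}\label{algebra}

Let $\A$ be a homologically unital $A_\infty$ category over $\K$.

\subsection{Duality maps}\label{dualitymaps}
The statements here concern cohomology only, so we may replace $\A$ by a dg category and work in the derived category of bimodules. Let $\A_\Delta$ be the diagonal bimodule. Then
\[
\HH_*(\A,\B)=H^*(\A_\Delta\otimes_{\A-\A}\B),\qquad
\HH^*(\A,\B)=H^*\hom_{\A-\A}(\A_\Delta,\B).
\]
For $\phi\in\HH^*(\A,\B)$ and $\alpha\in\HH_*(\A)$, the {\bf cap product} $\phi\cap\alpha\in\HH_*(\A,\B)$ is the image of $\alpha$ under $1\otimes\phi$.

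The graded commutative ring $\HH^*(\A)$ acts naturally on each bimodule $\B\simeq\A_\Delta\otimes_\A\B$, and hence on both groups above. On $\HH_*(\A,\B)$ a class $t$ acts as $t\otimes1$. This holds because $t\otimes1$ and $1\otimes t$ agree on $\A_\Delta\otimes_\A\A_\Delta\simeq\A_\Delta$.

Let $\A^!=\hom_{\A-\A}(\A_\Delta,\A_\Delta\otimes_\K\A_\Delta)$, and let
\[
\bar\mu:\A^!\otimes_{\A-\A}\B\longrightarrow\hom_{\A-\A}(\A_\Delta,\B)
\]
be the evaluation map. Any morphism $c:\A_\Delta\to\A^![n]$ gives {\bf duality maps}
\[
D_\B=\bar\mu\circ(c\otimes1):\HH_{*-n}(\A,\B)\longrightarrow\HH^*(\A,\B).
\]
They are natural in $\B$, and therefore $\HH^*(\A)$-linear. Write $D=D_{\A_\Delta}$. We assume neither that $\A$ is smooth nor that $c$ is invertible.

\begin{prop}\label{identities}
For homogeneous $\alpha,\alpha'\in\HH_*(\A)$, $\phi\in\HH^*(\A,\B)$ and $\beta\in\HH_*(\A,\B)$,
\begin{align}
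D(\alpha)\cdot\phi&=\pm D_\B(\phi\cap\alpha),\label{id1}\\
D(\alpha)D(\alpha')\cdot\beta&=\pm D(\alpha')\cdot\big(D_\B(\beta)\cap\alpha\big).\label{id2}
\end{align}
Moreover, the endomorphism $D(\alpha)$ of $\A_\Delta$ factors through a perfect bimodule.
\end{prop}

\begin{proof}
Equation \eqref{id1} is naturality with respect to $\phi:\A_\Delta\to\B$.

Capping with $\alpha$, with coefficients in $\A_\Delta\otimes_\K\A_\Delta$, defines a bimodule morphism $e_\alpha:\A^!\to\A_\Delta$. By the definition of evaluation, $\bar\mu(\gamma)\cap\alpha=\pm(e_\alpha\otimes1)\gamma$ for all $\gamma$. Put $t_\alpha=e_\alpha\circ c\in\HH^*(\A)$. Then, for every $\B$ and $\beta$,
\begin{equation}\label{talpha}
D_\B(\beta)\cap\alpha=\pm t_\alpha\cdot\beta .
\end{equation}
Take $\B=\A_\Delta$ and $\beta=\alpha'$, and apply $D$. By \eqref{id1} and linearity,
\[
D(\alpha)D(\alpha')=\pm D(\alpha')\,t_\alpha .
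\]
Letting both sides act on an arbitrary $\beta$ and using \eqref{talpha} gives \eqref{id2}.

Finally, a semi-free resolution of $\A_\Delta$ is a filtered union of perfect bimodules, and $\HH_*(\A,-)$ commutes with filtered unions. So $\alpha=p_*\alpha_P$ for a morphism $p:P\to\A_\Delta$ with $P$ perfect. Naturality gives $D(\alpha)=\pm p\circ D_P(\alpha_P)$.
\end{proof}

\subsection{Rescaling the Novikov parameter}\label{novikov}
Let $\Lambda$ be the field of series $\sum c_iq^{a_i}$ with $c_i\in\K$ and real exponents $a_i\to+\infty$. Let $v$ be its valuation. For $t>0$ let $\sigma_t$ be the automorphism $q^a\mapsto q^{ta}$.

Fix a subgroup $\Gamma\subset\R$ and a homomorphism $\ell:\Gamma\to\mathbb F_2\subset\K$. The subfield $\Lambda_\Gamma$ of series with exponents in $\Gamma$ carries the derivation
\[
\delta\Big(\sum c_iq^{a_i}\Big)=\sum\ell(a_i)c_iq^{a_i}.
\]
Put $R=\Lambda\otimes_\K\Lambda_\Gamma$, and define ring maps $ev_t:R\to\Lambda$ by $ev_t(a\otimes b)=\sigma_t(a)b$.

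\begin{lem}\label{specialize}
If $0\neq x\in R$, then $ev_t(x)\neq0$ for all but finitely many $t$. Consequently $R$ is a domain. The rank of a matrix over $R$, taken over the fraction field, is preserved by all but finitely many $ev_t$.
\end{lem}

\begin{proof}
A finite-dimensional $\K$-subspace of $\Lambda$ has a basis with distinct valuations. So we can write $x=\sum a_i\otimes b_i$ with all $a_i\neq0$ and the $v(b_i)$ distinct. The terms of $ev_t(x)$ have valuations $t\,v(a_i)+v(b_i)$. These are pairwise distinct for all but finitely many $t$, and then the sum is non-zero. The consequences follow by applying this to the factors of a product and to minors.
\end{proof}

Let $\M$ be a right $\A\otimes\Lambda$-module and $\N$ a left $\A\otimes\Lambda_\Gamma$-module. Suppose each $\M(L)$ and $\N(L)$ comes with a finite basis. Let $\sigma_t\M$ be obtained by applying $\sigma_t$ to the structure constants of $\M$. It is again a module, since $\A$ is defined over $\K$. Consider the bar complex over $\Lambda$,
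\[
\M\otimes_\A\N=\M\otimes T\A\otimes\N,\qquad d=d_\M+d_\A+d_\N,
\]
where $T\A$ is spanned by composable words, including the empty ones. Let $d'$ be the $\Lambda$-linear operator obtained by applying $\delta$ to the coefficients of $d_\N$.

\begin{prop}\label{rigidity}
Suppose there is a quasi-isomorphism $\M\to\sigma_\lambda\M$ with $\lambda>1$. Then $d'z$ is a boundary for every cycle $z\in\M\otimes_\A\N$.
\end{prop}

\begin{proof}
Let $\mathcal T_0\subset T\A$ be spanned by the consecutive subwords of the words occurring in $z$, and put $\mathcal T=\mathcal T_0+d_\A\mathcal T_0$. Since $d_\A$ is a coderivation of square zero, $\mathcal T$ is a finite-dimensional dg subcoalgebra. Hence
\[
C_t=\sigma_t\M\otimes\mathcal T\otimes\N
\]
is a finite-dimensional subcomplex of $\sigma_t\M\otimes_\A\N$, preserved by $d'$. Its basis does not depend on $t$.

Place the structure constants of $\M$ in the first factor of $R$ and those of $\N$ in the second. This gives a matrix $\partial$ over $R$ with $\partial^2=0$. Put $\partial'=(1\otimes\delta)\partial$. Then $ev_t(\partial)$ and $ev_t(\partial')$ are the operators $d$ and $d'$ on $C_t$. Differentiating $\partial^2=0$ shows that $d'$ is a chain map.

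The derivation $1\otimes\delta$ extends to the fraction field of $R$. If $\partial x=0$ over that field, differentiation gives $\partial'x=\partial\big((1\otimes\delta)x\big)$. So $\partial'(\ker\partial)\subset\operatorname{im}\partial$. Over any field, this inclusion is equivalent to
\[
\operatorname{rank}\begin{pmatrix}\partial&0\\ \partial'&\partial\end{pmatrix}=2\operatorname{rank}\partial .
\]
By Lemma \ref{specialize}, $d'$ therefore acts by zero on $H^*(C_t)$ for all but finitely many $t$.

Choose such a $t$ of the form $\lambda^j$, $j\geq1$. Composing twists of the given map yields a quasi-isomorphism $f:\M\to\sigma_t\M$. The induced map
\[
F(m\otimes a_k\otimes\cdots\otimes a_1\otimes y)=\sum_i f(m,a_k,\dots,a_{i+1})\otimes a_i\otimes\cdots\otimes a_1\otimes y
\]
is a quasi-isomorphism of the full bar complexes, by the length filtration. It sends $C_1$ into $C_t$. It commutes with $d'$, because the two operators act at opposite ends of a word. Thus $F(d'z)=d'(Fz)$ is a boundary, and so $d'z$ is one too.
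\end{proof}

\section{The open-closed ideal}\label{ideal}

We use the following results of Ganatra. Neither assumes non-degeneracy.
\begin{enumerate}
\item[(G1)] The map $\co$ is a ring homomorphism, and $\oc(\co(s)\cap\alpha)=s\cdot\oc(\alpha)$ \cite[\S5.5]{G}.
\item[(G2)] Discs with two outputs define a closed bimodule morphism $\mathcal{CY}:\A_\Delta\to\A^![n]$ \cite[Proposition 12.1]{G}. On $\HH_*(\A)$ it satisfies the Cardy condition $\bar\mu\circ\mathcal{CY}_\#=\co\circ\oc$ \cite[Theorem 1.4]{G}. An overall sign in this identity would not affect what follows.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main}]
Take $c=\mathcal{CY}$ in Section \ref{dualitymaps}. Then $D_\B$ is the map in (b), and $D=\co\circ\oc$ by (G2). The element $s=\oc(\alpha)$ of $I$ thus acts on Hochschild groups as $D(\alpha)$. Now \eqref{id1} and \eqref{id2} prove (b).

For (a), the ideal $I$ annihilates $SH^*(M)/I$. If $\co(x)=0$, then $xs=\oc(\co(x)\cap\alpha)=0$ by (G1), as in \cite[Proposition 1.1]{G}. The cokernel of $\co$ is a quotient of that of $D$, and the kernel of $\oc$ lies in that of $D$. The remaining claims therefore follow from (b).

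If $S$ meets $I$, localization kills all four modules in (a). Otherwise $S^{-1}(SH^*(M)/I)\neq0$, so the localized open-closed map is not surjective. This proves (c).
\end{proof}

\begin{rem}
If $1\in I$, the last assertion of Proposition \ref{identities} shows that $\A$ is smooth. Part (b) for Yoneda bimodules shows that $\mathcal{CY}$ is a quasi-isomorphism. This recovers \cite[Theorems 1.2 and 1.3]{G}. A short proof of smoothness in the compact setting appears in \cite{G2}.
\end{rem}

\section{Closed Lagrangians and Floer data}\label{floer}

\subsection{Periodic Lagrangians}
Let $K$ be a closed connected $n$-manifold. Consider a pair $(\iota,J)$ of a Lagrangian immersion $\iota:K\to M$ and a compatible almost complex structure. A {\bf $J$-bubble} is a non-constant $J$-holomorphic map from the closed upper half plane, with finite energy and relatively compact image, whose boundary values lift continuously to $K$.

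Given a compact set $C\subset M$, call $(\iota,J)$ {\bf unobstructed over $C$} if there are no $J'$-bubbles for any compatible $J'$ which agrees with $J$ on $C$. This is the familiar condition of being tautologically unobstructed, in a form which allows changes at infinity.

\begin{defn}\label{periodic}
The immersion $\iota$ is {\bf periodic} if there are $\lambda>1$, a diffeomorphism $g$ of $K$, a compact set $C$, and a smooth path $(\iota_\tau,J_\tau)_{\tau\in[0,1]}$ of pairs unobstructed over $C$, such that $[\iota_\tau^*\theta]\in H^1(K;\R)$ is constant and
\[
\iota_0=\iota,\qquad \iota_1=\psi^\lambda\circ\iota\circ g,\qquad J_1=\psi^\lambda_*J_0 .
\]
It is {\bf non-exact} if $[\iota^*\theta]\neq0$.
\end{defn}

Let $\J$ be the class of compatible structures which outside a compact set are of rescaled contact type in the sense of \cite{G}. This means that $dr\circ J=-c\,\theta/r$ for a constant $c>0$. The class is preserved by $\psi^t$.

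We may assume that all $J_\tau$ lie in $\J$. To arrange this, change $J_0$ away from $C\cup\psi^{1/\lambda}C$, change $J_1$ correspondingly, and interpolate without changing $J_\tau$ on $C$. Fix such a path, and put $J=J_0$.

Let $\Gamma\subset\R$ be the group of periods of $\iota^*\theta$. For $x\in K$, let $f(x)$ be the integral of $\iota^*\theta$ along a chosen path from a base point to $x$. For a path $c$ in $K$, put
\begin{equation}\label{exponent}
E(c)=\int_c\iota^*\theta+f(c(0))-f(c(1))\in\Gamma .
\end{equation}
This is additive under concatenation and invariant under homotopy with fixed endpoints.

\subsection{Moduli spaces and Floer data}
Our surfaces have exactly one boundary arc or circle labeled $K$, denoted $\partial_KS$. The other boundary components are labeled by objects of $\A$. Punctures at the ends of $\partial_KS$ are called {\bf mixed}. All other punctures are inputs, and are called {\bf exact}. We use five families:
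\begin{enumerate}
\item strips with $\partial_KS$ as one side, one mixed input, one mixed output, and $k\geq0$ exact inputs;
\item discs with two mixed outputs and $k\geq1$ exact inputs, one of them distinguished;
\item discs with two mixed inputs, $k\geq0$ exact inputs, and a marked point on $\partial_KS$;
\item the disc bounded by $\partial_KS$, with one interior input and one boundary marked point;
\item round annuli of any modulus, with a marked point on the circle $\partial_KS$ and $k\geq1$ exact inputs on the other circle, a distinguished one having argument opposite to the marked point.
\end{enumerate}
These are the domains used in \cite{A} for the Yoneda modules and the Cardy relation, except that the output in $CW^*(K,K)$ has become a marked point. We use the same compactifications.

Write $L_\rho=(\psi^\rho)^{-1}L$. In \cite{A,G}, an end of {\bf weight} $w$ carries the pullback by $\psi^w$ of a fixed datum $(L,L',H,J_t)$, namely
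\begin{equation}\label{weight}
\big(L_w,\ L'_w,\ w^{-1}H\circ\psi^w,\ (\psi^w)^*J_t\big).
\end{equation}
Chords of all weights are identified by the flow. Pulling back a whole Floer datum by $\psi^w$, a {\bf conformal rescaling}, does not change the operation it defines. We allow all positive weights.

For each $L$, fix data for the Floer complexes of $(L,K)$ and of $(K,L)$. Each consists of a constant $\rho>0$, a compactly supported Hamiltonian whose chords between $L_\rho$ and $\iota$ are non-degenerate, and a generic path in $\J$ equal to $J$ on the $K$ side. Chords come with a lift of their endpoint to $K$. There are finitely many of them.

\begin{defn}\label{datum}
A {\bf Floer datum} on one of our surfaces consists of a one-form $\bH\in\Omega^1(S,C^\infty(M))$, a family $J_S:S\to\J$, and a positive function $\rho$ on $\partial S\setminus\partial_KS$, subject to the following conditions.
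\begin{enumerate}
\item[(i)] Exact ends carry the fixed data of \cite{G} with some weights. Mixed ends carry the data just chosen.
\item[(ii)] Outside a compact subset of $M$ we have $\bH=r^2\alpha$, where $d\alpha\leq0$ and $\alpha$ vanishes along $\partial S\setminus\partial_KS$. On cylindrical ends and necks we add the bounded monotone perturbation of \cite[\S4.1]{G}, with the data there in the form prescribed in that section.
\item[(iii)] $J_S=J$ along $\partial_KS$.
\end{enumerate}
\end{defn}

There is no condition on $\alpha$ along $\partial_KS$, and $K$ is never moved by the Liouville flow. We consider solutions of
\[
(du-X_{\bH})^{0,1}=0
\]
with $u(z)\in L_{\rho(z)}$ on boundary labeled $L$, together with a lift of $u|_{\partial_KS}$ to $K$. A marked point, if present, must lift to a fixed point $p\in K$. Let $E(u)$ be the value of \eqref{exponent} on the lifted boundary, with its boundary orientation.

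\begin{lem}\label{existence}
Given the Floer data defining $\A$ and $\oc$, there are regular Floer data on the families (1)--(5) which are consistent with gluing and with the given data up to conformal rescaling.
\end{lem}

\begin{proof}
For any weights at the exact inputs there is a closed $\alpha$ as in (ii) which vanishes on the mixed ends. Indeed, Stokes' theorem only prescribes its integral along $\partial_KS$, which is unconstrained. The weights and the remaining choices range over contractible spaces.

In a degenerate surface, the components meeting $\partial_KS$ are joined along mixed nodes, where their data already match. The other components form trees. Each tree is attached by its output to a single exact input, because no component meeting $\partial_KS$ has an exact output. We rescale the components of the tree successively, starting at its root, to make the weights match. The usual induction over strata \cite[\S9]{S2} now applies.

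Translation-invariant strips are regular by our generic choices. For the other surfaces it suffices to perturb $\bH$ in the thick part of $S$, by terms supported in a compact neighborhood of $\iota(K)$. Every solution meets this region, so the standard transversality argument applies, also with a constraint on the marked point.
\end{proof}

\begin{lem}\label{compact}
Fix a family of surfaces, its exact inputs, and $E_0\in\R$. The solutions with $E(u)\leq E_0$ form a space which is compact up to breaking along ends and degeneration of the domain. The same holds over compact families of Floer data.
\end{lem}

The proof is in Appendix \ref{compactness}.

\subsection{Floer-theoretic operations}
We count rigid solutions with weight $q^{E(u)}$. By Lemma \ref{compact} the counts lie in $\Lambda_\Gamma$. The exponent is additive under gluing, and components not meeting $\partial_KS$ contribute zero to it. The boundaries of one-dimensional moduli spaces therefore give the usual relations, with the original structure constants of $\A$ and $\oc$.

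Family (1) defines a right module $\M(L)=CF(L,K)$ and a left module $\N(L)=CF(K,L)$. We extend scalars in $\M$ to $\Lambda$, which places us in the situation of Section \ref{novikov}.

Family (2) defines a bimodule morphism $\A_\Delta\to\N\otimes\M$. As in \cite{A}, it induces a chain map
\[
\Delta:CC_*(\A)\longrightarrow CC_*(\A,\N\otimes\M)=\M\otimes_\A\N .
\]
Families (3) and (4) define linear maps which vanish on boundaries,
\[
\mu_p:\M\otimes_\A\N\longrightarrow\Lambda,\qquad \chi_p:CH^*(M)\longrightarrow\Lambda ,
\]
where $CH^*(M)$ is the symplectic cochain complex.

\subsection{The action of the Liouville flow}

\begin{prop}\label{scaling}
There is a quasi-isomorphism $\M\to\sigma_\lambda\M$.
\end{prop}

\begin{proof}
Push the data defining $\M$ forward by $\psi^\lambda$:
\[
(\iota,\ \bH,\ J_S,\ \rho)\longmapsto\big(\psi^\lambda\iota,\ \lambda\,\bH\circ\psi^{1/\lambda},\ \psi^\lambda_*J_S,\ \rho/\lambda\big).
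\]
This replaces $\alpha$ by $\alpha/\lambda$, and an end \eqref{weight} of weight $w$ by one of weight $w/\lambda$. On components not meeting $\partial_KS$ it is a conformal rescaling. The result is thus a consistent choice of data for $(\psi^\lambda\iota,J_1)$, over the same category $\A$.

Solutions correspond by $u\mapsto\psi^\lambda\circ u$. This preserves the generators of $\A$ at the exact inputs. If we replace $f$ by $\lambda f$, it multiplies $E(u)$ by $\lambda$. The module defined by the new data is therefore $\sigma_\lambda\M$. After reparametrizing $K$ by $g$, it is a module for the pair $(\iota_1,J_1)$.

It remains to compare the two ends of the path $(\iota_\tau,J_\tau)$. The forms $\iota_\tau^*\theta$ differ from $\iota^*\theta$ by exact forms. So we may use the single exponent \eqref{exponent} for all $\tau$, at the cost of multiplying generators by powers of $q$.

Count strips as in (1), without dividing by translation, with data interpolating between the two choices. At the point $s$ of $\partial_KS\cong\R$ use the pair $(\iota_{\tau(s)},J_{\tau(s)})$. The integral of $u^*\theta$ along this moving boundary differs from $E(u)$ by a bounded amount, and each pair is unobstructed. Hence the proof of Lemma \ref{compact} applies, and the count is a module morphism.

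Its linear term is a continuation map. The reversed path gives a homotopy inverse to that map by the usual homotopy of homotopies, which again involves only the pairs $(\iota_\tau,J_\tau)$.
\end{proof}

\section{The Cardy condition}\label{cardy}

The next statement is the analogue for $K$ of \cite[Proposition 1.3]{A}.

\begin{prop}\label{cardyK}
For every Hochschild cycle $a$ we have $\mu_p(\Delta a)=\chi_p(\oc(a))$. Moreover $\chi_p(1)=1$.
\end{prop}

\begin{proof}
Consider the one-dimensional spaces of solutions on the annuli (5). By Lemma \ref{compact} and the description of the compactified domains in \cite[\S6]{A}, their ends are of three kinds.

First, the annulus can degenerate at an interior node, into an open-closed disc and the disc (4). These ends contribute $\chi_p\circ\oc$. Second, it can degenerate at two mixed nodes, into discs of types (2) and (3). These ends contribute $\mu_p\circ\Delta$. The terms $f(x)$ in \eqref{exponent} cancel at the nodes, so the exponents add correctly. Third, a strip or an $A_\infty$ disc can break off at the exact inputs. These ends factor through the Hochschild differential, and contribute zero on a cycle. This proves the first identity.

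The unit of $SH^*(M)$ counts planes with one output. By gluing, $\chi_p(1)$ counts unpunctured discs with boundary on $K$ and marked point at $p$. Deform their Floer datum by turning off the perturbation on the neck, then scaling $\bH$ to zero, and finally moving $J_S$ to $J$. All of this stays within Definition \ref{datum}, so the count does not change. At the end only constant discs remain, since $(\iota,J)$ is unobstructed. They are regular, and exactly one lifts to $p$.
\end{proof}

Now suppose that $\iota$ is non-exact. Then $\Gamma$ is a non-zero free abelian group of finite rank. Choose a homomorphism $\ell:\Gamma\to\mathbb F_2$ and a generic loop $\gamma:[0,1]\to K$ based at $p$ with $\ell(E(\gamma))=1$. Use this $\ell$ to define $d'$.

\begin{lem}\label{monodromy}
If $z\in\M\otimes_\A\N$ is a cycle and $d'z$ is a boundary, then $\mu_p(z)=0$.
\end{lem}

\begin{proof}
Consider pairs $(\tau,u)$, where $\tau\in[0,1]$ and $u$ is a solution on a disc (3) whose marked point lifts to $\gamma(\tau)$. Take the part of the lifted boundary between the $\N$-input and the marked point, with its boundary orientation. Extend it along $\gamma|_{[0,\tau]}$ to a path $c_u$ joining that input and $p$. Both $E(u)$ and $E(c_u)$ are locally constant on the space of pairs. Define
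\[
h,\ h':\M\otimes_\A\N\longrightarrow\Lambda
\]
by counting rigid pairs with the weights $q^{E(u)}$ and $\ell(E(c_u))\,q^{E(u)}$ respectively.

The boundary of a one-dimensional space of pairs consists of the solutions at $\tau=0$, the same solutions at $\tau=1$, and the breakings which make up $d$. With the first weight, the two endpoint contributions cancel. This gives $h\circ d=0$.

With the second weight, the endpoint contributions of a solution differ by $\ell(E(\gamma))q^{E(u)}=q^{E(u)}$, so they add up to $\mu_p$. A breaking contributing to $d_\M$ or $d_\A$ does not affect $c_u$. When an $\N$-strip $u'$ breaks off, $E(c_u)$ is the sum of $E(u')$ and the corresponding number for the remaining disc. The extra weight $\ell(E(u'))$ is exactly the one defining $d'$. Hence
\[
\mu_p=h'\circ d+h\circ d' .
\]
If $dz=0$ and $d'z=dz'$, we obtain $\mu_p(z)=h(dz')=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
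Let $a$ be a Hochschild cycle of any collection $\A$, and put $z=\Delta a$. By Propositions \ref{scaling} and \ref{rigidity}, $d'z$ is a boundary. Lemma \ref{monodromy} and Proposition \ref{cardyK} give
\[
\chi_p(\oc(a))=\mu_p(z)=0 .
\]
So $\chi_p$ vanishes on $I(\A)$. Since $\chi_p(1)=1$, we conclude that $1\notin I(\A)$.
\end{proof}

\section{Some consequences}\label{consequences}

\subsection{Torus bundles}
Let $B\in SL_2(\Z)$ have eigenvalues $\lambda>1$ and $\lambda^{-1}$. Choose linear coordinates on $\R^2$ with $x\circ B=\lambda^{-1}x$ and $y\circ B=\lambda y$. The {\bf torus bundle manifold} is
\[
V=V_B=(\R_s\times T^2\times\R_z)\big/\big((s,v,z)\sim(s,Bv,z+\log\lambda)\big),\qquad
\theta=se^z\,dx+e^{-z}\,dy .
\]
In the coordinates $(p_x,p_y)=(se^z,e^{-z})$, this is the canonical form on $\{p_y>0\}\subset T^*T^2$. Thus
\[
\psi^t(s,v,z)=(t^2s,\ v,\ z-\log t),
\]
and $V$ is the completion of $\{|s|\leq1\}=[-1,1]\times Y$, where $Y$ is the mapping torus of $B$. The fields $\partial_s,\partial_z$ frame a Lagrangian subbundle, so $TV$ is trivial as a complex bundle.

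The torus $T=\{s=z=0\}$ is Lagrangian, and $\theta|_T=dy$ is not exact. Also $\pi_2(V,T)=0$, since $T$ is a fiber of $Y\to S^1$. Finally
\begin{equation}\label{return}
\psi^\lambda(0,v,0)=(0,Bv,0),
\end{equation}
so $\psi^\lambda T=T$.

\begin{prop}\label{subdomain}
Let $P$ be a point, or a Liouville manifold containing a closed connected exact Lagrangian $Q$. Let $U$ be the completion of a Liouville domain $\bar U$, and suppose there is a finite covering $\pi:V\times P\to U$ preserving Liouville forms. Then every Liouville manifold $M$ containing $\bar U$ as a Liouville subdomain contains a non-exact periodic Lagrangian.
\end{prop}

\begin{proof}
If $P$ is a point, put $Q=P$. The Liouville flow embeds $U$ in $M$ as an invariant open set. Let $K=T\times Q$, and define
\[
\tilde\iota_\tau(v,b)=\big((0,v,0),\ \psi_P^{\lambda^\tau}(b)\big),\qquad \iota_\tau=\pi\circ\tilde\iota_\tau .
\]
The class $[\iota_\tau^*\theta]=[dy]$ is constant and non-zero. By \eqref{return}, $\iota_1=\psi^\lambda\circ\iota_0\circ(B^{-1}\times\mathrm{id})$.

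Enlarge $\bar U$ by the flow so that it contains the images of all $\iota_\tau$, and let $r_U$ be the radial coordinate of $U$. Choose $J_0$ to be Liouville invariant on $\{\frac12\leq r_U\leq2\lambda\}$, with $\theta\circ J_0=dr_U$ there. Then $J_1=\psi^\lambda_*J_0$ agrees with $J_0$ near $\{r_U=\lambda\}$. Join the two by a path $J_\tau$ which is constant near this hypersurface. Put $C=\psi^{2\lambda}\bar U$.

Suppose that $J'$ agrees with $J_\tau$ on $C$, and that $u$ is a $J'$-bubble for $\iota_\tau$. Since $u$ has finite energy, there is an exhaustion of the half plane by half discs whose semicircular arcs have images of length tending to zero. The boundary of each sufficiently large such half disc therefore maps into the interior of $\psi^\lambda\bar U$.

We apply the integrated maximum principle of \cite[Lemma 7.2]{AS}. For a regular value $c$ close to $\lambda$, let $S'$ be the part of the half disc mapped outside the interior of $\psi^c\bar U$. Its area is
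\[
\int_{\partial S'}u^*\theta=-\int_{\partial S'}d(r_U\circ u)\circ j\leq0 .
\]
So $S'$ is empty, and $u$ stays in a compact subset of $U$.

It follows that $u$ lifts to $V\times P$, with boundary on the embedded Lagrangian $\tilde\iota_\tau(K)$. By removal of singularities the lift extends to a disc. That disc has zero area, because $\pi_2(V,T)=0$ and $\psi_P^{\lambda^\tau}Q$ is exact. This contradiction shows that each $(\iota_\tau,J_\tau)$ is unobstructed over $C$.
\end{proof}

Taking $P$ to be a point and $M=U=V$ proves Theorem \ref{examples}(a).

\subsection{Removing the topology}
We use two standard results.
\begin{enumerate}
\item[(W)] Let $W$ be a compact connected $m$-dimensional cobordism with $(W,\partial_-W)$ $k$-connected, where $k\leq m-4$. Then $W$ has a handle decomposition on $\partial_-W$ with no handles of index $\leq k$ \cite[Theorem 3]{W}.
\item[(E)] Let $W$ be a cobordism of dimension $2n>4$, built on the boundary of a Liouville domain from handles of index $\leq n$. If the symplectic form extends over $W$ as a non-degenerate two-form, then the Liouville structure extends over $W$ as a Weinstein cobordism (Eliashberg; see \cite[Theorem 13.1]{CE}).
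\end{enumerate}

Let $\Sigma$ be the completed Milnor fiber $\{a^2+b^3=1\}\subset\C^2$, with Liouville form induced from the standard one. It is a once-punctured torus, and its vanishing cycles give exact circles. The map $\varphi(a,b)=(-a,e^{2\pi i/3}b)$ has order six and preserves the Liouville form.

This map is the monodromy of the singularity, so its mapping torus $N$ is the complement of the trefoil in $S^3$ \cite{Mil}. In particular $N$ is a homology circle, $\pi_1N$ is normally generated by a meridian, and $\varphi^*-1$ is invertible on $H^1(\Sigma;\Z)$.

\begin{proof}[Proof of Theorem \ref{examples}(b)]
Let $U=(V_{B^6}\times\Sigma)/\Z_6$. Here the generator acts by the deck transformation of $V_{B^6}\to V_B$ and by $\varphi$. Then $U$ is homotopy equivalent to the mapping torus of $B\times\varphi$ on $T^2\times\Sigma$. By the Wang sequence,
\[
H^4(U;\Z)=\operatorname{coker}\big(\varphi^*-1:H^1(\Sigma;\Z)\to H^1(\Sigma;\Z)\big)=0,
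\]
and the higher groups vanish too. The bundle $TU$ is the sum of the pullback of $TV_B$ and a line bundle pulled back from $N$. So $c_1(U)=0$.

The domain $\bar U$ has a spine of codimension two. Hence $\partial\bar U$ is connected and $\pi_1\partial\bar U\to\pi_1\bar U$ is onto. Attach subcritical Weinstein $2$-handles along isotropic circles generating $\pi_1\partial\bar U$. Choose the framings of their symplectic normal line bundles so that a trivialization of $\det TU$ extends over the handles.

The resulting domain $\bar M$ and its boundary are simply connected. We have $c_1(\bar M)=0$, and $H^k(\bar M;\Z)=0$ for $k\geq4$. By duality and the Hurewicz theorem, $(\bar M,\partial\bar M)$ is $2$-connected. Applying (W) and reversing the decomposition gives handles of index at most $3$. Proposition \ref{subdomain} applies with $P=\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}(c)]
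Let $F_0=(\Sigma\times T^*S^1)/\Z_6$, where the generator acts by $\varphi$ and by rotation through $\pi/3$. This Liouville manifold is diffeomorphic to $N\times\R$. Attach a Weinstein $2$-handle along a Legendrian knot representing a meridian of $N$. The resulting manifold $F$ is simply connected and acyclic, hence contractible. For $n\geq4$ put
\[
U=V\times F_0\times(T^*S^1)^{n-4}\ \subset\ X=V\times F\times(T^*S^1)^{n-4}.
\]
The manifold $U$ is finitely covered by $V\times P$ with $P=\Sigma\times(T^*S^1)^{n-3}$, and $P$ contains an exact Lagrangian torus. By Proposition \ref{subdomain}, it suffices to realize a domain $\bar X$ for $X$ as a Liouville subdomain of a ball.

We first simplify its handle decomposition. As a product, $\bar X$ has handles of index at most $3+2+(n-4)=n+1\leq2n-3$. So $\partial\bar X$ is connected and $\pi_1\partial\bar X\cong\pi_1\bar X$. On the other hand, $\bar X$ is homotopy equivalent to $Y\times T^{n-4}$, which has dimension $n-1$. Therefore
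\[
H_j(\bar X,\partial\bar X;\Z[\pi_1])\cong H^{2n-j}(\bar X;\Z[\pi_1])=0\qquad\text{for }j\leq n ,
\]
and $(\bar X,\partial\bar X)$ is $n$-connected. Since $n\leq2n-4$, (W) shows that $\bar X$ can be built from handles of index at most $n-1$.

The bundle $TX$ is trivial as a complex bundle. By the Smale--Hirsch theorem there is an immersion $\bar X\to\C^n$ whose differential is homotopic to such a trivialization. In general position it is injective on an $(n-1)$-dimensional spine, and hence near that spine. Shrinking $\bar X$ into this neighborhood gives a smooth embedding $\bar X\subset\operatorname{int}B^{2n}$. Under it, $d\theta$ is homotopic through non-degenerate forms to the standard symplectic form. So $d\theta$ extends to a non-degenerate form on $B^{2n}$.

Let $W=B^{2n}\setminus\operatorname{int}\bar X$. The spine has codimension at least $n+1$, so $W$ is $(n-1)$-connected by general position, and so is the pair $(W,\partial B^{2n})$. By (W), the cobordism $W$ is built on $\partial\bar X$ from handles of index at most $n$. Now (E) extends the Liouville structure of $\bar X$ over the ball.
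\end{proof}

\subsection{Weinstein structures}

\begin{proof}[Proof of Corollary \ref{notweinstein}]
Let $(M,\theta)$ contain a non-exact periodic Lagrangian $\iota$. Suppose that $\theta'$ is the Liouville form of a Weinstein structure on $M$ with $d\theta'=d\theta$, and let $\psi'^{\,t}$ be its flow.

We may assume that $\theta'-\theta$ is exact, as in \cite[Lemma 11.2]{CE}. Indeed, represent its class by a closed form which on the conical end of $(M,\theta)$ is pulled back from the boundary. The dual symplectic vector field has bounded $r$-component, so it is complete. Pulling $\theta'$ back by its flow corrects the class.

The maps $g_t=\psi'^{\,t}\circ(\psi^t)^{-1}$, $1\leq t\leq\lambda$, then form an isotopy of exact symplectomorphisms starting at the identity. Append the path $(g_t\circ\iota_1,(g_t)_*J_1)$ to the one in Definition \ref{periodic}, and enlarge $C$ to $\bigcup_tg_t(C)$. The new path ends at $(\psi'^{\,\lambda}\circ\iota\circ g,\ \psi'^{\,\lambda}_*J_0)$. Thus $\iota$ is non-exact and periodic for $\theta'$.

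Take a Weinstein sublevel set containing the enlarged $C$ and the images of all these immersions. Its completion $M'$ is a Weinstein manifold of finite type, embedded in $M$ as an invariant open set. The pairs remain unobstructed in $M'$, because bubbles have relatively compact image. By Theorem \ref{obstruction}, $M'$ is degenerate in characteristic two.

This contradicts \cite[Theorem 1.4]{CDGG}, which states that for a Weinstein manifold of finite type the open-closed map of the collection of cocores is an isomorphism.
\end{proof}

\appendix
\section{Action, energy and compactness}\label{compactness}

We prove Lemma \ref{compact}. Constants below may depend on the Floer data and the exact inputs, but not on $u$.

\subsection{Energy}
The energy identity reads
\[
E_{geo}(u)=\int_S d\big(u^*\theta-\bH(u)\big)+\int_S\mathcal R(u),
\]
where $\mathcal R$ is the curvature of $\bH$. It vanishes on strip-like ends and necks. It is non-positive on cylinders, by monotonicity of the perturbation. On the thick part of $S$ it differs by a bounded term from $r^2d\alpha\leq0$. The last integral is therefore bounded above.

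Apply Stokes' theorem to the first integral. The ends contribute actions. These are bounded, since the exact inputs are fixed and there are only finitely many mixed chords.

On a boundary component labeled $L$, write $u=(\psi^\rho)^{-1}(u_0)$ with $u_0$ in $L$. Since $\theta$ vanishes on the Liouville field, $u^*\theta=\rho^{-1}d(f_L\circ u_0)$, where $f_L$ is the bounded primitive of $\theta|_L$. Integration by parts bounds this contribution. The integral of $\bH(u)$ there is bounded because $\alpha$ vanishes.

Along $\partial_KS$ the map $u$ stays in a compact set. So the integral of $\bH(u)$ is bounded, although $\alpha$ need not vanish, and the integral of $u^*\theta$ is $E(u)$ up to a bounded term. Altogether,
\[
0\leq E_{geo}(u)\leq E(u)+C_0 .
\]

A circle in a cylindrical end or neck separates $\partial_KS$ from the exact inputs. The same computation on each of its two sides shows that the action of $u$ along this circle lies in $[-C_1,E_0+C_1]$.

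\subsection{Confinement}
We use two estimates from \cite[Appendix A]{G}.

The first is \cite[Proposition A.3]{G}, which bounds $r\circ u$ on the perturbed cylinders, away from their collars. Its proof takes place on the cylinder. It uses the rest of the surface only through two-sided bounds on the actions of circles, which we have just obtained.

The second is \cite[Proposition A.2]{G}, the maximum principle for $r\circ u$ on the rest of the surface, including those collars. It is a local statement at points where $r\circ u$ is large. It requires $J_S\in\J$, $\bH=r^2\alpha$ and $d\alpha\leq0$. At a boundary point it also requires a cylindrical Lagrangian and the vanishing of $\alpha$ along the boundary. These conditions hold by Definition \ref{datum} except along $\partial_KS$, where $r\circ u$ is bounded in any case.

Together the two estimates confine all solutions with $E(u)\leq E_0$ to a fixed compact set.

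\subsection{Bubbling}
Suppose the gradient blows up along a sequence of solutions. Rescaling produces a non-constant holomorphic plane or half plane, with finite energy and relatively compact image. Planes, and half planes with boundary on some $L_\rho$, are excluded by exactness. A half plane arising on $\partial_KS$ is $J$-holomorphic by Definition \ref{datum}(iii). Its boundary lifts to $K$, since the rescaled lifts are equicontinuous. It would thus be a $J$-bubble, and there are none.

So the gradients are uniformly bounded, and the boundary lifts are equicontinuous. With the energy bound and the non-degeneracy of chords and orbits, the usual Floer compactness argument gives convergence to broken solutions. \qed

\end{document}
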